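# Doubly transitive codes achieve capacity on the Gaussian channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every binary linear code with a doubly transitive automorphism group achieves capacity on the binary-input Gaussian channel: at any fixed rate below capacity, its bit error probability is at most $n^{-c}$. In particular, extended BCH codes achieve Gaussian capacity with vanishing block error probability. Symmetry alone was previously known to imply capacity only on erasure channels. Our theorem covers all symmetric channels satisfying a unimodality condition. For the remaining symmetric channels we obtain rates close to capacity.

## 1. Introduction

We write binary linear codes multiplicatively, as subgroups $\mathcal C\le\{\pm1\}^n$, and exclude the trivial code $\{\mathbf 1\}$. A code is *doubly transitive* if its permutation automorphisms act transitively on ordered pairs of distinct coordinates. Examples are Reed–Muller (RM) codes, extended primitive BCH codes, all other affine-invariant codes, and extended quadratic residue codes.

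A uniform codeword $X$ is sent over a binary memoryless symmetric (BMS) channel $W$, with output $Y$. Let $P_b(\mathcal C,W)$ and $P_B(\mathcal C,W)$ be the optimal bit and block error probabilities.

### Previous work

Kudekar, Kumar, Mondelli, Pfister, Şaşoğlu and Urbanke [1] proved that doubly transitive codes achieve capacity on the erasure channel. They obtained vanishing bit error in general, and vanishing block error for RM and BCH codes. They asked whether their approach extends to other BMS channels. It rests on sharp thresholds for monotone Boolean functions, and monotonicity is lost when the channel makes errors.

For RM codes, capacity on all BMS channels was proved by Reeves and Pfister [2] for bit error and by Abbe and Sandon [3] for block error. These proofs and their generalizations [4, 5] need *nesting*: the code must have suitable punctured versions of almost the same rate. They do not cover BCH or quadratic residue codes.

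Without nesting, the best general method is that of Hązła, Samorodnitsky and Sberlo [6], which converts erasure performance into weight bounds. It works below the cutoff rate $1-\log_2(1+Z_W)$, where $Z_W$ is the Bhattacharyya parameter. Kougang-Yombi and Hązła [7] improve this for codes of linear minimum distance. At rate $1/2$ on the Gaussian channel, the cutoff rate corresponds to $E_b/N_0\approx2.46$ dB and capacity to $0.19$ dB.

### Results

Let $h=\frac12\log\frac{W(y\mid+1)}{W(y\mid-1)}$. Under input $+1$, the law of $h$ is $e^h q(dh)$ for an even measure $q$, plus a possible atom at $+\infty$. Call $W$ **unimodal** if, apart from a possible atom at $0$, the measure $q$ has a density that is nonincreasing in $|h|$.

The Gaussian channel with signal-to-noise ratio $t$ is unimodal, since $q(dh)\propto e^{-h^2/2t}dh$. So are the erasure channel and all memoryless Gaussian fading channels with fading known to the receiver.

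**Theorem 1.** *Let $W$ be unimodal and $R<\operatorname{Cap}(W)$. There are $c>0$ and $n_0$ such that every doubly transitive code of length $n\ge n_0$, rate at most $R$ and minimum distance $d$ satisfies*
$$P_b(\mathcal C,W)\le n^{-c},\qquad P_B(\mathcal C,W)\le 2n^{1-c}/d .$$

**Corollary 2.** *Extended primitive narrow-sense BCH codes achieve capacity, with vanishing block error probability, on every unimodal channel. Extended quadratic residue codes, which have rate $1/2$, have vanishing bit error probability on every unimodal channel of capacity above $1/2$.*

The polynomial rate comes from a result that does not need unimodality. Write $W_p$ for the channel that keeps the output of $W$ with probability $p$ and otherwise replaces it by an erasure $*$.

**Theorem 3.** *Let $V$ be a BMS channel with finitely many outputs and no zero transition probabilities, and let $0<p_0<1$. There are $\epsilon_0,c>0$ and $n_0$ such that, for all doubly transitive codes of length $n\ge n_0$,*
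$$P_b(\mathcal C,V_{p_0})\le\epsilon_0\quad\Longrightarrow\quad P_b(\mathcal C,V)\le n^{-c}.$$

For an arbitrary BMS channel $W$ of capacity in $(0,1)$, let $\pm\beta$ be the values of $h$ for the binary symmetric channel (BSC) of the same capacity. Define $a>0$ by $a\coth a-1=\beta\tanh\beta$, and put
$$R^*(W)=\frac1{\log 2}\left(a\coth a-\log\cosh a-\frac{\arctan(\sinh a)}{\sinh a}\right).$$

**Theorem 4.** *The conclusion of Theorem 1 holds for every such $W$ and every $R<R^*(W)$.*

For the BSC of capacity $0.50$ we have $R^*\approx0.46$, while the cutoff rate is about $0.30$. As the capacity tends to zero, $R^*/\operatorname{Cap}\to1$, while the cutoff rate of the BSC is asymptotic to half its capacity.

We do not prove exact capacity on the BSC, which is not unimodal. The decoders are not efficient, and $n_0$ in Theorem 1 comes from a compactness argument.

### Outline

Below capacity, one bit can be estimated with constant advantage, as in [3]. Averaging the estimator over a few extra erasures gives a noise-stable function with small influences. In the limit, such a function is a function $\Phi(g)$ of independent Gaussians, each of which is a low-degree polynomial in the channel noise.

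We compare the true noise with the noise implied by a second codeword, drawn from the posterior. They give two Gaussian vectors $g$ and $g'$. Linearity of the code forces all derivatives of $\Phi$ at $g$ and $g'$ to agree, up to a sign that records whether the two codewords disagree on the bit. It follows that the relevant part of $g-g'$ has zero gradient with respect to the noise.

Conditioned on the *two* codewords, the noise is strongly log-concave. So this part of $g-g'$ is constant. It changes sign when the codewords are exchanged, so it is zero. Hence the codewords agree on the bit.

Sections 3 and 4 carry out this argument. Section 5 proves Theorem 3, and Section 6 finishes the other proofs.

## 2. Preliminaries

Entropies are in nats, and rates and capacities are in bits. The letters $c,C$ denote positive constants independent of the code and of $n$.

A function $F$ of the channel output is **covariant** if
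$$F(xy)=x_1F(y)\qquad\text{for all }x\in\mathcal C\text{ and all }y.$$
The posterior mean $m_1=\mathbb E[X_1\mid Y]$ is covariant. Hence
$$\mathbb E m_1^2=\mathbb E[X_1m_1]=\mathbb E[m_1\mid X=\mathbf 1].\tag{1}$$
The same holds if $Y_1$ is omitted. A posterior sample has the wrong first bit with probability $\epsilon=(1-\mathbb Em_1^2)/2$. With $H_2$ the binary entropy function,
$$P_b\le\epsilon\le2P_b,\qquad P_b\le H(X_1\mid Y)\le H_2(P_b).\tag{2}$$

### Comparing channels

Let $I_W(b)$ be the mutual information across $W$ when the input has mean $b$, and let $M_k(W)=\mathbb E\tanh^{2k}h$. Expanding the logarithm gives
$$I_W(b)=\sum_{k\ge1}\frac{M_k(W)(1-b^{2k})}{2k(2k-1)},\qquad J_W(b):=-I_W''(b)=\mathbb E\frac{\sinh^2h}{1+(1-b^2)\sinh^2h}.\tag{3}$$
The first two $h$-derivatives of the last integrand are $O(e^{4|h|})$, uniformly in $b$. Also $I_{W_p}=pI_W$. The next lemma is the classical tensorization of the "less noisy" and "more capable" orders.

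**Lemma 5.** *Let $Y,Y'$ be the outputs of $X$ through $W,W'$.*

*(a) If $J_W\ge J_{W'}$, then $H(X_1\mid Y)\le H(X_1\mid Y')$.*

*(b) If $I_W\ge I_{W'}$, then $H(X\mid Y)\le H(X\mid Y')$.*

*Proof.* Change the channel at one coordinate $j$ at a time, conditioning on all other outputs. For any function $S$ of $X$,
$$I(S;Y_j)=I_W(\mathbb EX_j)-\mathbb E\,I_W(\mathbb E[X_j\mid S]).$$
For (a), take $S=X_1$ and use concavity of $I_W-I_{W'}$. For (b), take $S=X$. ∎

### Product spaces

Let $\mu$ have full support on a finite set $\Omega$. For $F\in L^2(\mu^n)$, let $F=\sum_SF_S$ be its orthogonal (Efron–Stein) decomposition and $F^{=k}$ its degree-$k$ part. Put
$$NF=\sum_kkF^{=k},\qquad T_s=e^{-sN},\qquad \operatorname{Inf}_jF=\|F-\mathbb E_jF\|_2^2,\qquad \mathcal I(F)=\sum_j\operatorname{Inf}_jF.$$
The operator $T_s$ resamples each coordinate with probability $1-e^{-s}$. Let $\omega^{j\to y}$ be $\omega$ with coordinate $j$ set to $y$, and define
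$$\nabla F(\omega)=\Big(\sqrt{\mu(y)/2}\,\big[F(\omega^{j\to y})-F(\omega)\big]\Big)_{j,y}.$$
Then $\mathbb E|\nabla F|^2=\mathcal I(F)=\langle F,NF\rangle$, and pointwise
$$2\,\nabla F\cdot\nabla G=F\,NG+G\,NF-N(FG).\tag{4}$$
Also $|\nabla F|^2\asymp\sum_j(\operatorname{osc}_jF)^2$, where $\operatorname{osc}_j$ is the oscillation in coordinate $j$. So the Efron–Stein inequality gives $\operatorname{Var}F\le C\,\mathbb E|\nabla F|^2$ under *any* product measure on $\Omega^n$.

We use three standard consequences of hypercontractivity [8, Chapter 10], with constants depending on the smallest atom of $\mu$. First, all $L^q$ norms with $q<\infty$ are equivalent on functions of bounded degree. The other two are
$$\|T_sF\|_{2+cs}\le\|F\|_2,\qquad \mathcal I(F)\ge c\|F\|_2^2\log\frac{\|F\|_2}{\|F\|_1}.\tag{5}$$

## 3. A log-concave coupling

Call a channel $U$ **regular** if, for some $A,\eta>0$, its output is a pair $(a,h)$ of the following form. The state $a\in[0,A]$ is independent of the input $x$. Given $a$ and $x$, the variable $h$ has density proportional to $e^{xh-\eta h^2}$ on $[-a,a]$, with $h=0$ if $a=0$. If $U$ is regular, so is $U_p$.

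**Lemma 6.** *If $W$ is unimodal and $R<\operatorname{Cap}(W)$, then some regular channel degraded from $W$ has capacity above $R$.*

*Proof.* An even unimodal density is a mixture of indicators of intervals $[-a,a]$. So $W$ is equivalent to a channel that reveals a state $a\in[0,\infty]$ and a variable $h$ of density proportional to $e^{xh}$ on $[-a,a]$. Here $a=\infty$ means that the input is revealed.

If $a=\infty$, simulate an output of state $A$. If $A<a<\infty$, erase. Then erase with probability $1-e^{-\eta h^2}$. Since this probability is even in $h$, the resulting channel is regular. Its capacity tends to $\operatorname{Cap}(W)$ as $\eta\to0$ and then $A\to\infty$. ∎

A **quantization** $V$ of $U$ with mesh $\zeta$ forgets $a$ and rounds $h$ randomly, without bias, to one of its two neighbours in $\zeta\mathbb Z$. Let $\mu$ be its output law under input $+1$. The support $\Omega$ of $\mu$ is finite and symmetric, and $V(y\mid x)=\mu(xy)>0$.

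The half log-likelihood ratio of the rounded output is within $2\zeta$ of $h$. If $U$ has positive capacity, (3) therefore gives
$$J_V/J_U\to1\ \text{ uniformly},\qquad \operatorname{Cap}(V)\to\operatorname{Cap}(U)\qquad(\zeta\to0).\tag{6}$$

For $G:\Omega^n\to\mathbb R$ and $x\in\{\pm1\}^n$, write $(G\circ x)(y)=G(xy)$.

**Lemma 7.** *Let $\mathcal C$ be any linear code. Send $\mathbf 1$ over a regular channel $U$. Let $\omega$ be the quantized output, and let $x\in\mathcal C$ be a posterior sample given the unquantized output. Then $\omega$ and $x\omega$ both have law $\mu^n$, and every $G:\Omega^n\to\mathbb R$ satisfies*
$$\mathbb E\big(G(\omega)-G(x\omega)\big)^2\le C\,\mathbb E\big|\nabla(G-G\circ x)(\omega)\big|^2.\tag{7}$$

*Proof.* The posterior probability of $x$ is $e^{x\cdot h}/Z(h)$, where $Z(h)=\sum_{x'\in\mathcal C}e^{x'\cdot h}$. Condition on $x$ and on the states $a_j$. Then $h$ has density proportional to
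$$\exp\big((\mathbf 1+x)\cdot h-\eta|h|^2-\log Z(h)\big)$$
on the box $\prod_j[-a_j,a_j]$.

This density is invariant under $h\mapsto xh$, because $\mathcal C$ is a group and $x^2=\mathbf 1$. Thus $\omega$ and $x\omega$ have the same conditional law, and $\gamma=G-G\circ x$ has conditional mean zero.

Since $\log Z$ is convex, the density is also $2\eta$-strongly log-concave. The Brascamp–Lieb inequality [9] gives
$$\operatorname{Var}\psi\le(2\eta)^{-1}\sum_j\mathbb E(\partial\psi/\partial h_j)^2$$
for Lipschitz $\psi$. Take $\psi(h)=\mathbb E[\gamma(\omega)\mid h]$, for which $|\partial\psi/\partial h_j|\le\zeta^{-1}\mathbb E[\operatorname{osc}_j\gamma\mid h]$. The Efron–Stein inequality bounds $\operatorname{Var}(\gamma\mid h)$ by $C\,\mathbb E[|\nabla\gamma|^2\mid h]$. Add the two variances and average over $x$ and the states. ∎

This is the only place where the shape of the channel matters.

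## 4. Weak recovery implies strong recovery

**Theorem 8.** *Let $\mu$ have full support on a finite set $\Omega=-\Omega$, and suppose $\mu$ is not invariant under $y\mapsto-y$. Consider a sequence of linear codes, each with a random pair $(\omega,x)\in\Omega^n\times\mathcal C$. Assume that $\omega$ and $x\omega$ have law $\mu^n$ and that (7) holds with a uniform constant. Suppose there are covariant functions $F=F_n$ and a constant $\lambda>1$ with*
$$\sum_k\lambda^k\|F^{=k}\|_2^2\le1,\qquad\max_j\operatorname{Inf}_jF\to0,\qquad\liminf\|F\|_2>0.$$
*Then $\mathbb P(x_1=-1)\to0$.*

*Proof.* It suffices to prove convergence along an arbitrary nonprincipal ultrafilter, and all limits below are taken along it. Let $\mathcal L$ be the Hilbert space of $L^2$-bounded sequences of functions, modulo sequences whose norm tends to zero. Let $\mathcal P_k\subset\mathcal L$ be the closed subspace of sequences that are homogeneous of degree $k$ and whose largest influence tends to zero. By hypercontractivity, products of bounded-degree sequences are well defined in $\mathcal L$.

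### Step 1. Gaussian coordinates

This step is a version of the polynomial decompositions of De and Servedio [10] and of Herry, Malicet and Poly [11]. We give a proof, since we also need the associated calculus.

Choose an orthonormal basis $(\phi_\nu)$ of the mean-zero functions on $\Omega$. For an index $i=(j,\nu)$ at *site* $j$, put $\xi_i=\phi_\nu(\omega_j)$. Each $Q\in\mathcal P_k$ has the form
$$Q=\sum A_{i_1\dots i_k}\xi_{i_1}\cdots\xi_{i_k},$$
where the tensor $A$ is symmetric and vanishes whenever two indices share a site. We have $\|Q\|_2^2=k!\|A\|^2$. The influence condition says that $\max_j\|A^j\|\to0$, where $A^j$ is the slice with first index at site $j$.

Let $A'$ be the tensor of $Q'\in\mathcal P_l$, and contract any number of indices of $A$ with indices of $A'$. The part of the result in which a free index of $A$ and a free index of $A'$ share a site has squared norm at most
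$$C\sum_j\|A^j\|^2\|A'^j\|^2\to0.\tag{8}$$

Let $Q\diamond Q'\in\mathcal P_{k+l}$ be the degree-$(k+l)$ part of $QQ'$. By (8), its tensor is the symmetrization of $A\otimes A'$, up to $o(1)$. Thus $\diamond$ is the product of formal polynomials in the $\xi_i$. Formal differentiation is given by $\partial_iu=\mathbb E_j[\xi_iu]$. Put
$$\partial_Q=\sum A_{i_1\dots i_k}\partial_{i_1}\cdots\partial_{i_k}.$$
On functions homogeneous of degree $l$, Cauchy–Schwarz gives $\|\partial_Q\|\le\binom lk^{1/2}\|Q\|_2$.

For $k\ge1$, call $G\in\mathcal P_k$ *primitive* if it is orthogonal to $\mathcal P_r\diamond\mathcal P_{k-r}$ for all $0<r<k$. View its tensor $A$ as a matrix with $r$ row indices and $k-r$ column indices. We claim that its largest singular value $\varrho$ tends to zero.

Otherwise, the unit singular vectors $u=Av/\varrho$ and $v=A^{\mathsf T}u/\varrho$ are symmetric tensors, vanish on repeated sites, and have slices tending to zero. They define elements of $\mathcal P_r$ and $\mathcal P_{k-r}$ whose $\diamond$-product has inner product $k!\lim\varrho>0$ with $G$. This proves the claim.

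Consequently, contracting some but not all indices of a primitive tensor with a bounded tensor gives $o(1)$. For primitive $G,G'$ we obtain
$$GQ=G\diamond Q+\partial_GQ,\qquad \partial_G(Q\diamond Q')=\partial_GQ\diamond Q'+Q\diamond\partial_GQ',\qquad\partial_GG'=\langle G,G'\rangle.\tag{9}$$
For the first identity, expand the product. At each common site, write $\phi_\nu\phi_{\nu'}$ as $\delta_{\nu\nu'}$ plus a mean-zero function. Terms using a mean-zero function vanish by (8). The remaining terms are contractions, and only the empty and full contractions of $G$ survive. In the second identity, the omitted Leibniz terms contain partial contractions of $G$. The third is immediate if $\deg G\ge\deg G'$, and otherwise its left side is a partial contraction of $G'$.

By induction on $k$, the $\diamond$-products of primitives span a dense subspace of $\mathcal P_k$. So there is a finite or countable orthonormal family of primitives $G^1,G^2,\dots$, of degrees $k_1,k_2,\dots$, whose $\diamond$-monomials have every $F^{=l}$ in their closed span. By (9),
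$$G^a\,G^{\diamond\alpha}=G^{\diamond(\alpha+e_a)}+\alpha_aG^{\diamond(\alpha-e_a)}.$$
This is the Hermite recursion, so $G^{\diamond\alpha}=\mathrm{He}_\alpha(G^1,G^2,\dots)$. This element is homogeneous of degree $k\cdot\alpha=\sum_ak_a\alpha_a$. In particular, it has mean zero when $\alpha\ne0$.

Hence the limiting joint moments of the $G^a$ are those of independent standard Gaussians $g=(g_a)$. The map $\Pi(g)\mapsto\Pi(G)$ on polynomials extends to an isometry $\iota:L^2(g)\to\mathcal L$. We have $F=\iota\Phi$, where
$$\Phi=\sum_\alpha\Phi_\alpha\frac{\mathrm{He}_\alpha}{\sqrt{\alpha!}}\ne0,\qquad\sum_\alpha\lambda^{k\cdot\alpha}\Phi_\alpha^2\le1.\tag{10}$$
By (9), the operator $\partial_{G^a}$ corresponds to $\partial_a=\partial/\partial g_a$.

### Step 2. Derivatives preserve covariance

Call a sequence $u$ *analytic* if $\sum_l\lambda_1^l\|u^{=l}\|_2^2$ is bounded for some $\lambda_1>1$. We claim that every $\iota(\partial^\alpha\Phi)$ is represented by an analytic sequence of exactly covariant functions.

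Since $\mu$ is not symmetric, there is an odd function $\chi$ on $\Omega$ with $\mathbb E\chi=1$. Define a one-site operator by
$$\mathcal D_\nu u=\mathbb E[\phi_\nu u_{\rm even}]+\mathbb E[\phi_\nu u_{\rm odd}]\,\chi .$$
It commutes with $y\mapsto-y$, kills constants, and satisfies $\mathbb E\mathcal D_\nu u=\mathbb E[\phi_\nu u]$. For $G\in\mathcal P_k$, define $\mathcal D_G$ like $\partial_G$, with $\mathcal D_\nu$ at site $j$ in place of $\partial_{(j,\nu)}$. Then $\mathcal D_G$ commutes with all sign changes, so it preserves covariance.

For any $Q$ homogeneous of degree $l$, we claim that
$$\|(\mathcal D_G-\partial_G)Q\|_2\le C_k\,l^{(k+1)/2}\big(\max_j\operatorname{Inf}_jG\big)^{1/2}\|Q\|_2.\tag{11}$$
Group the terms as $\mathcal D_G=\sum_{|S|=k}\mathcal D_S$, so that $\|\mathcal D_S\|\le C_k\|G_S\|_2$. The function $\mathcal D_SQ_T$ vanishes unless $S\subseteq T$. Its components lie on the sets $T\setminus S'$ with $S'\subseteq S$, and the component with $S'=S$ is its contribution to $\partial_GQ$. So for $\|u\|_2=1$,
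$$|\langle u,(\mathcal D_G-\partial_G)Q\rangle|\le C_k\sum_{S'\subsetneq S\subseteq T}\|Q_T\|_2\,\|G_S\|_2\,\|u_{T\setminus S'}\|_2.$$
Over this index set, $\sum\|Q_T\|_2^2\le(2l)^k\|Q\|_2^2$. Since $S$ meets $T\setminus S'$, we also have
$$\sum\|G_S\|_2^2\|u_{T\setminus S'}\|_2^2\le2^kl\max_j\operatorname{Inf}_jG.$$
Cauchy–Schwarz gives (11).

The norms of $\partial_G$ and $\mathcal D_G$ grow polynomially in $l$, and these operators never raise degree. Thus $\mathcal D_{G^a}$ maps an analytic representative of $\iota\Psi$ to an analytic representative of $\iota(\partial_a\Psi)$. Iterating from $F$ proves the claim.

### Step 3. Two limiting identities

Put $d^a=\nabla(G^a-G^a\circ x)(\omega)$. All moments of the entries of the array
$$\big(G^a(\omega),\ G^a(x\omega),\ d^a\cdot d^b,\ x_1\big)_{a,b}$$
are bounded. So the array converges in law, with all joint moments, to some $(g,g',B,\sigma)$. Each of $g,g'$ is a standard Gaussian sequence. We must show that $\sigma=1$ almost surely.

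Let $\mathcal H$ be the Hilbert space of sequences $v$ with $|v|_{\mathcal H}^2=\sum_ak_av_a^2<\infty$. By (4) and (9), $\nabla G^a\cdot\nabla G^b\to k_a\delta_{ab}$ in $L^2$. Also, for any $u$, the entries of $\nabla(u\circ x)(\omega)$ are a permutation of those of $\nabla u(x\omega)$, up to bounded factors. Hence, almost surely, $B$ extends to a quadratic form on $\mathcal H$ with $0\le B(v)\le C|v|_{\mathcal H}^2$.

Apply (7) to finite sums $\sum_av_aG^a$ and pass to the limit. By density,
$$\mathbb E(v\cdot g-v\cdot g')^2\le C\,\mathbb EB(v)\qquad\text{for every fixed }v\in\mathcal H.\tag{12}$$

For $\Psi=\partial^\alpha\Phi$, the gradient $\partial\Psi=(\partial_a\Psi)_a$ lies in $L^2(g;\mathcal H)$ by (10). We claim that almost surely
$$\Psi(g')=\sigma\Psi(g),\qquad B\big(\partial\Psi(g)\big)=0.\tag{13}$$

Let $u$ be the covariant representative of $\iota\Psi$ from Step 2. Given $\delta>0$, choose a finite Hermite sum $\Pi$ with $\mathbb E(\Psi-\Pi)^2+\mathbb E|\partial\Psi-\partial\Pi|_{\mathcal H}^2\le\delta^2$. Since $u$ is analytic, we can pass to the limit degree by degree to get
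$$\lim\big[\|u-\Pi(G)\|_2^2+\mathcal I(u-\Pi(G))\big]\le\delta^2.$$
The identity $u\circ x=x_1u$ now gives $\|\Pi(g')-\sigma\Pi(g)\|_2\le2\delta$. Letting $\delta\to0$ proves the first part of (13).

The identity $u\circ x=x_1u$ holds at every point of $\Omega^n$, so we may also take its gradient. This gives
$$\lim\mathbb E\big|\nabla(\Pi(G)\circ x)(\omega)-x_1\nabla\Pi(G)(\omega)\big|^2\le C\delta^2.$$
We have the chain rule $\nabla\Pi(G)=\sum_a\partial_a\Pi(G)\nabla G^a+o_{L^2}(1)$. Indeed, each term of the Taylor remainder at site $j$ contains at least two increments of the $G^a$. By Hölder's inequality and hypercontractivity, the total squared error is at most $C_\Pi\sum_{j,a}(\operatorname{Inf}_jG^a)^2\to0$, where $a$ runs over the variables of $\Pi$. The chain rule also holds after composition with $x$. Therefore
$$\lim\mathbb E\Big|\sum_a\partial_a\Pi(G(x\omega))\,\nabla(G^a\circ x)(\omega)-x_1\sum_a\partial_a\Pi(G(\omega))\,\nabla G^a(\omega)\Big|^2\le C\delta^2.$$
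The first part of (13), applied to each $\partial_a\Psi$, gives $\mathbb E|\partial\Pi(g')-\sigma\partial\Pi(g)|_{\mathcal H}^2\le4\delta^2$. So replacing $\partial_a\Pi(G(x\omega))$ by $x_1\partial_a\Pi(G(\omega))$ costs at most $C\delta$ in limiting $L^2$ norm. We obtain $\mathbb EB(\partial\Pi(g))\le C\delta^2$, with $C$ independent of $\Pi$. Letting $\delta\to0$ completes the proof of (13).

### Step 4. A zero–one law

Let $\mathcal E(g)$ be the closed span in $\mathcal H$ of the vectors $\partial(\partial^\alpha\Phi)(g)$ over all $\alpha$. Let $\mathcal Z$ be the event that $\partial^\alpha\Phi(g)=0$ for all $\alpha$, including $\alpha=0$.

Fix $r$. By (10), for almost every $(g_a)_{a>r}$, each $\partial^\alpha\Phi$ and its $\mathcal H$-valued gradient have exponentially decaying Hermite coefficients in $g_1,\dots,g_r$. By Mehler's formula, they are entire functions of these variables. Taylor's theorem then shows that neither $\mathcal E(g)$ nor $\mathcal Z$ depends on $g_1,\dots,g_r$.

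Kolmogorov's zero–one law gives $\mathbb P(\mathcal Z)=0$, because $\Phi\ne0$. Applied to $\operatorname{dist}(v,\mathcal E(g))$ for $v$ in a countable dense set, it also shows that $\mathcal E(g)$ is almost surely a deterministic subspace $\mathcal E$.

The null set of the bounded nonnegative form $B$ is a closed subspace. By (13), it contains $\mathcal E$ almost surely. So (12) gives $v\cdot g=v\cdot g'$ almost surely, for each $v\in\mathcal E$.

Each $\Psi=\partial^\alpha\Phi$ has its gradient in $\mathcal E$. By the Gaussian Poincaré inequality in the directions $\ell^2$-orthogonal to $\mathcal E$, it is a function of the variables $(v\cdot g)_{v\in\mathcal E}$ alone. Hence $\Psi(g')=\Psi(g)$ almost surely. Comparing with (13) gives $\mathbb P(\sigma=-1)\le\mathbb P(\mathcal Z)=0$. ∎

**Proposition 9.** *Let $U$ be regular and $R<\operatorname{Cap}(U)$. Then $P_b(\mathcal C,U)\to0$ as $n\to\infty$, uniformly over doubly transitive codes of rate at most $R$.*

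*Proof.* Take any sequence of such codes. By (6), choose a quantization $V$ and $p<1$ with $p\operatorname{Cap}(V)>R$. Let $Y$ be the output of $V_p$, and put $Y_{-1}=(Y_2,\dots,Y_n)$ and $f=\mathbb E[X_1\mid Y_{-1}]$. As in [3], the chain rule and transitivity give
$$R\log2\ge\frac{I(X;Y)}n\ge H(Y_1\mid Y_{-1})-H(Y_1\mid X_1)\ge p\operatorname{Cap}(V)\log2-I(X_1;Y_{-1}).$$
Since $I(X_1;Y_{-1})\le\log2\cdot\mathbb Ef^2$, we get $\mathbb Ef^2\ge p\operatorname{Cap}(V)-R>0$.

For $\omega\in\Omega^n$, let $F(\omega)$ be the average of $f$ when each coordinate of $\omega$ is erased with probability $1-p$. Then $F$ is covariant, and $\mathbb E_{\mu^n}F=\mathbb Ef^2$ by (1).

The one-site map $u\mapsto pu+(1-p)u(*)$ preserves means and multiplies variances by at most $p$. Hence $\sum_kp^{-k}\|F^{=k}\|_2^2\le1$, and so $\mathcal I(F)=O(1)$. Coordinate $1$ has no influence on $F$, and the other influences are equal by double transitivity. So all influences are $O(1/n)$.

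Theorem 8 now applies to the coupling of Lemma 7, and $P_b(\mathcal C,U)\le\mathbb P(x_1=-1)$ by (2). ∎

## 5. Proof of Theorem 3

The posterior error probabilities are comparable to first derivatives of the logarithm of a partition function. When errors are rare, symmetry of the second derivatives means that bit $j$ influences bit $i$ only when *both* are unreliable. We turn this into an inequality between noise correlations at times $t$ and $2t$.

We may assume $\operatorname{Cap}(V)>0$. Let $p\in[p_0,p_1]$, where $p_1=(1+p_0)/2$. Constants in this section depend only on $V$ and $p_0$, and $n$ is large. We work on the product space of outputs $\omega$ of $V_p$ under input $\mathbf 1$. Its one-site atoms are bounded below uniformly in $p$.

Let $m(\omega)$ be the posterior mean vector, and put
$$u_i=\frac{1-m_i}2,\qquad\epsilon(p)=\mathbb Eu_1,\qquad L=\log\frac1\epsilon,\qquad D=1+\frac{dL}{dp}.$$
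By (1), $\mathbb Eu_1^2=\epsilon/2$. Changing one coordinate of $\omega$ changes $u_i$ by at most a constant factor. Orthogonality of posterior increments gives
$$\frac d{dp}\mathbb Em_1^2=\sum_j\mathbb E\big[(m_1(\omega)-m_1(\omega^{j\to*}))^2\mid\omega_j\ne*\big]\ge\mathcal I(m_1).$$
Thus $L$ is nondecreasing, and
$$\mathcal I(u_1)\le D\epsilon.\tag{14}$$

Put $s=1/D$ and write $\bar f=T_sf$. Let $\Delta_j^yf=f(\omega^{j\to y})-f(\omega^{j\to*})$. Then $|\nabla f|^2\asymp\sum_{j,y}(\Delta_j^yf)^2$ and $\Delta_j^yT_t=e^{-t}T_t\Delta_j^y$.

**Lemma 10.** *Pointwise, $|\nabla\bar f|^2\le C\|f\|_\infty^2/s$. If $|f|\le u_i$, then also*
$$|\nabla\bar f|^2\le Cs^{-1}\bar u_i^2\log(e/\bar u_i).$$

*Proof.* Fix $\omega$ and $y$, and let $\hat\omega$ be the $T_s$-resampled version of $\omega$. Then
$$b_j:=\bar f(\omega^{j\to y})-\bar f(\omega)=\mathbb E[f(\hat\omega)\zeta_j],$$
where $1+\zeta_j$ is a likelihood ratio depending only on $\hat\omega_j$. The $\zeta_j$ are independent and centred, with $|\zeta_j|\le C/s$ and $\mathbb E\zeta_j^2\le C/s$. Bessel's inequality gives the first claim.

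For the second, $|\Delta_j^yf|\le Cu_i$ implies $\|b\|_\infty\le C\bar u_i$. Take $q=2\log(e/\bar u_i)$. Hölder's and Bernstein's inequalities give
$$|b|^2\le\bar u_i^{1-1/q}\Big\|\sum_jb_j\zeta_j\Big\|_q\le C\bar u_i\Big(|b|\sqrt{q/s}+\bar u_iq/s\Big).$$
Hence $|b|^2\le C\bar u_i^2q/s$. ∎

### Decorrelation

Let $\delta=n^{-1/30}$. Supplement $V_p$ by an independent Gaussian observation of signal-to-noise ratio $\delta$. This adds an independent $N(\delta,\delta)$ variable to $h$. By (3), the combined channel satisfies
$$J\le pJ_V+C\delta\le(p+C_0\delta)J_V\tag{15}$$
for a constant $C_0$.

Write $H(p)=H(X_1\mid Y)$ for the channel $V_p$. Call $p$ **good** if $H(p)-H(p+C_0\delta)\le\sqrt\delta$. Since $H$ is bounded and monotone, the remaining $p$ have measure $O(\sqrt\delta)$.

**Lemma 11.** *Let $p$ be good, $t\ge0$, and $\Sigma_{ij}=T_t(\bar u_i\bar u_j)-T_t\bar u_i\,T_t\bar u_j$. For $i\ne j$,*
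$$\mathbb E\Sigma_{ij}^2\le Cs^{-1/2}n^{-1/60}.$$

*Proof.* For now let $X$ be uniform on $\mathcal C$. For $0\le\tau\le\delta$, let $\Xi_\tau=\tau X+\mathcal B_\tau$, where $\mathcal B$ is an independent Brownian motion. Let $m^\tau$ and $K^\tau$ be the posterior mean and covariance of $X$ given $Y$ and $\Xi_{\le\tau}$. Pinsker's inequality, (15) and Lemma 5(a) give
$$\mathbb E|m^\tau-m|^2\le2n\sqrt\delta.\tag{16}$$

We use two standard facts from stochastic localization (see [12]):
$$\int_0^\delta\mathbb E\|K^\tau\|_{\rm HS}^2\,d\tau\le n,\qquad \mathbb E[K^{\tau'}\mid Y,\Xi_{\le\tau}]\preceq\frac{\mathrm{Id}}{\tau'-\tau}\quad(\tau'>\tau).$$
The first holds because $m^\tau$ is a martingale in $[-1,1]^n$ with diffusion coefficient $K^\tau$. The second follows by comparing $m^{\tau'}$ with the estimator $(\Xi_{\tau'}-\Xi_\tau)/(\tau'-\tau)$.

Let $P^\tau$ be the part of $K^\tau$ with eigenvalues above $n^{2/5}$, so that $\operatorname{tr}P^\tau\le n^{-2/5}\|K^\tau\|_{\rm HS}^2$. Bound $\mathbb E\operatorname{tr}(P^\tau P^{\tau'})$ by Cauchy–Schwarz when $|\tau-\tau'|\le n^{-1/5}$, and by the second fact otherwise. This gives
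$$\mathbb E\Big\|\int_0^\delta P^\tau d\tau\Big\|_{\rm HS}^2\le4n^{4/5},\qquad\text{hence}\qquad\mathbb E\Big\|\int_0^\delta K^\tau d\tau\Big\|_{\rm op}\le3n^{2/5}.$$
By the symmetry of the code and channel, these norm bounds and (16) remain valid conditionally on $X=\mathbf 1$, which we now assume. Since $|Kv|^2\le\|K\|_{\rm HS}\,v^{\mathsf T}Kv$, Cauchy–Schwarz shows that every random unit vector $v$ satisfies
$$\int_0^\delta\mathbb E|K^\tau v|\,d\tau\le2n^{9/20}.\tag{17}$$

Form a stationary chain $\omega\to\tilde\omega\to\hat\omega$ using $T_t$ and then $T_s$. Evaluate $m$, $m^\tau$ and $K^\tau$ at the output $\hat\omega$. The matrix $\Sigma(\omega)$ is the conditional covariance of $\bar u(\tilde\omega)$. Let $v=v(\omega)$ be a top unit eigenvector, and put
$$f_\tau(\tilde\omega)=\mathbb E[v\cdot m^\tau\mid\omega,\tilde\omega].$$
By (16) and the Efron–Stein inequality conditional on $\omega$,
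$$\mathbb E\|\Sigma\|_{\rm op}\le Cn\sqrt\delta+C\,\mathbb E|\nabla f_\tau(\tilde\omega)|^2.$$

We bound this gradient in two ways. Lemma 10 gives $|\nabla f_\tau|\le C\sqrt{n/s}$. Also, adding $a$ to the half log-likelihood ratio at site $j$ changes $v\cdot m^\tau$ by exactly
$$(K^\tau v)_j\,\frac{\tanh a}{1+m_j^\tau\tanh a}.$$
A change of output symbol has bounded $a$, so $|\nabla f_\tau|\le C\,\mathbb E[|K^\tau v|\mid\omega,\tilde\omega]$. Multiply the two bounds, average over $\tau$, and use (17):
$$\mathbb E\|\Sigma\|_{\rm op}\le Cn\sqrt\delta+C\delta^{-1}s^{-1/2}n^{19/20}\le Cs^{-1/2}n^{59/60}.$$
Finally, $\operatorname{tr}\Sigma\le n$ and double transitivity give $n(n-1)\mathbb E\Sigma_{ij}^2\le n\,\mathbb E\|\Sigma\|_{\rm op}$. ∎

### The differential inequality

**Lemma 12.** *There are $L_0,c>0$ such that, if $p$ is good and $L_0\le L\le\log n$, then*
$$D\ge c\min\big(L^2,\sqrt{L\log n}\big).$$

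*Proof.* We may assume $D\le\log n$. By (5) and (14), we already have $D\ge cL$.

Let $\ell(y)$ be the half log-likelihood ratio of the symbol $y$, and put
$$Z(\omega)=\sum_{x\in\mathcal C}\exp\sum_j\ell(\omega_j)(x_j-1).$$
Then
$$\Delta_i^y\log Z=\log\big(1+(e^{-2\ell(y)}-1)\,u_i(\omega^{i\to*})\big),$$
which is at most $Cu_i$ in absolute value. Fix $y_0$ with $\ell(y_0)<0$, and let $w=\Delta_1^{y_0}\log Z$. Then $w\asymp u_1$ pointwise. Since $w$ is a Lipschitz function of $u_1(\omega^{1\to*})$, (14) gives $\mathcal I(w)\le CD\epsilon$. Define
$$\rho(t)=\|T_t\bar w\|_2^2/\epsilon.$$
This function is nonincreasing, and $\rho(0)\le C$. Jensen's inequality over the degrees gives $\rho(s)\ge c$.

For $i\ne j$, let
$$\kappa_{ij}=\kappa_{ji}=\Big(\sum_{y,y'}\big(T_s\Delta_i^y\Delta_j^{y'}\log Z\big)^2\Big)^{1/2}.$$
We have
$$\sum_{j\ne i}\kappa_{ij}^2\le\frac Cs\,\bar u_i^2\log\frac e{\bar u_i},\qquad\|\kappa_{ij}\|_{2+cs}^2\le\frac{C\epsilon}{sn}.\tag{18}$$
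The first bound is Lemma 10. For the second, apply hypercontractivity to one factor of $T_s=T_{s/2}T_{s/2}$. Then use $\mathcal I(T_{s/2}f)\le C\|f\|_2^2/s$ with $f=\Delta_i^y\log Z$, together with double transitivity.

Let $0<\eta\le1$, and put $z_i=\bar u_i+\eta$ and $r_i=T_{2t}z_i/z_i$. Reversibility and the arithmetic–geometric mean inequality give $\mathbb E[\kappa\,T_{2t}\kappa]\le\mathbb E[\kappa^2\,T_{2t}z/z]$ for any function $\kappa$ and any positive function $z$. Taking $z=z_1z_j$, we obtain
$$-\epsilon\rho'(t)=2\mathcal I(T_t\bar w)\le C\sum_{j\ne1}\mathbb E[\kappa_{1j}T_{2t}\kappa_{1j}]\le C\sum_{j\ne1}\mathbb E\big[\kappa_{1j}^2\big(r_1r_j+\eta^{-2}|\Sigma_{1j}|\big)\big],\tag{19}$$
where $\Sigma$ is taken at time $2t$.

Since $\kappa_{1j}=\kappa_{j1}$ and some automorphism exchanges $1$ and $j$, we have $\mathbb E[\kappa_{1j}^2r_1r_j]\le\mathbb E[\kappa_{1j}^2r_1^2]$. By (18), the first part of (19) is at most
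$$\frac Cs\,\mathbb E\left[\frac{\bar u_1^2\log(e/\bar u_1)}{(\bar u_1+\eta)^2}\big((T_{2t}\bar u_1)^2+\eta^2\big)\right]\le\frac{C\epsilon}s\log\frac e\eta\,\big(\rho(2t)+\eta\big).$$
Here we used $x\log(e/x)/(x+\eta)\le\log(e/\eta)$ and $x/(x+\eta)\le\min(1,x/\eta)$ for $0<x\le1$.

For the second part of (19), use Hölder's inequality, (18), Lemma 11 and $|\Sigma_{1j}|\le1$. It is at most $C\epsilon s^{-1}\eta^{-2}\theta^3$, where $\theta=n^{-cs}$. Choosing $\eta=\min(1,\rho(2t)+\theta)$ yields
$$-s\rho'(t)\le C\big(\rho(2t)+\theta\big)^{3/4}.\tag{20}$$
In the other direction, (5) and $\|T_t\bar w\|_1\le C\epsilon$ give
$$-\rho'(t)\ge cL\rho(t)\qquad\text{whenever }\rho(t)\ge\sqrt\epsilon.\tag{21}$$

Let $\Lambda=C_1D/L$ for a large constant $C_1$. Since $D\ge cL$, we may take $\Lambda$ to exceed any fixed constant. Put $\rho_k=\rho(2^ks)$, so that $\rho_0\ge1/\Lambda$. Whenever $\rho_k\ge\sqrt\epsilon$, (20) and (21) give
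$$\rho_{k+1}\ge(\rho_k/\Lambda)^{4/3}-\theta,\qquad\rho_k\le\Lambda e^{-2^k/\Lambda}.\tag{22}$$

Suppose that $\max(\theta,\sqrt\epsilon)\le e^{-\Lambda}$. The numbers $b_k=\Lambda^{7-8(4/3)^k}$ satisfy $b_0=1/\Lambda$ and $(b_k/\Lambda)^{4/3}=\Lambda b_{k+1}$. By induction, $\rho_k\ge b_k$ as long as $b_k\ge e^{-\Lambda}$.

Choose $k$ with $3\Lambda^2\le2^k\le6\Lambda^2$. Then $(4/3)^k\le(6\Lambda^2)^{0.42}$, so $\rho_k\ge b_k\ge e^{-\Lambda}$. But (22) gives $\rho_k\le\Lambda e^{-3\Lambda}$, a contradiction.

Therefore $C_1D/L\ge\min(cD^{-1}\log n,\,L/2)$, which proves the lemma. ∎

To finish the proof of Theorem 3, note that $L(p_0)\ge\log(1/2\epsilon_0)$ is as large as we wish. We may assume $L(p_1)\le\log n$. At good $p$, Lemma 12 gives
$$\Big(\frac1{L^2}+\frac1{\sqrt{L\log n}}\Big)\frac{dL}{dp}\ge c.$$
The left side is nonnegative at all other $p$. Integrating over $[p_0,p_1]$ gives
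$$\frac1{L(p_0)}+2\sqrt{\frac{L(p_1)}{\log n}}\ge c',$$
with $c'$ independent of $\epsilon_0$. For small $\epsilon_0$ this forces $L(p_1)\ge c''\log n$. Hence $P_b(\mathcal C,V)\le\epsilon(p_1)\le n^{-c''}$. ∎

## 6. The remaining proofs

**Proof of Theorem 1.** Take $U$ from Lemma 6, and choose $q<p_0<1$ with $q\operatorname{Cap}(U)>R$. By (6), some quantization $V$ satisfies $p_0J_V\ge qJ_U$.

Proposition 9 gives $P_b(\mathcal C,U_q)\to0$ uniformly. By Lemma 5(a) and (2), also $P_b(\mathcal C,V_{p_0})\to0$ uniformly. Theorem 3 gives $P_b(\mathcal C,V)\le n^{-c}$, and $V$ is degraded from $W$.

For the block error, decode each bit and output the nearest codeword. This fails only if at least $d/2$ bits are wrong, so Markov's inequality applies. ∎

**Proof of Corollary 2.** Both families are doubly transitive (see [1]). The extended BCH code of length $n=2^m$ designed for $t$ errors has redundancy at most $mt+1$ and distance at least $2t+2$. At rate at most $R$, this gives $d\ge2(1-R)n/m$, so $P_B=O(n^{-c}\log n)$. Consecutive BCH dimensions differ by at most $m$, so every limiting rate is available. ∎

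**Proof of Theorem 4.** Let $W'$ be the unimodal channel in which $h$ has density $e^h/(2\sinh a)$ on $[-a,a]$ under input $+1$. Direct integration gives
$$\operatorname{Cap}(W')=\frac{\mathbb E[h-\log\cosh h]}{\log2}=R^*(W),\qquad\mathbb E[h\tanh h]=a\coth a-1.$$

We claim that $I_W\ge I_{\rm BSC}\ge I_{W'}$. The first inequality is known [13], and the same argument gives both. For any BMS channel, $M_k^{1/k}$ is nondecreasing in $k$. So $d_k=\tanh^{2k}\beta-M_k$ changes sign at most once, from positive to negative. Now use (3).

- For $W$, equality of capacities says $\sum_kd_k/(2k(2k-1))=0$. Since $1-b^{2k}$ is nondecreasing in $k$, we get $I_{\rm BSC}\le I_W$.
- For $W'$, the choice of $a$ says $\sum_kd_k/(2k-1)=0$. Since $(1-b^{2k})/2k$ is nonincreasing in $k$, we get $I_{\rm BSC}\ge I_{W'}$.

Choose $p_0<1$ with $p_0R^*(W)>R$, and let $Y^p$ be the output of $W_p$. Theorem 1 for $W'_{p_0}$, together with (2) and Lemma 5(b), gives $H(X\mid Y^{p_0})\le n^{1-c}$.

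Put $f_p=\mathbb E[X_1\mid Y^p_{-1}]$. Then
$$-\frac d{dp}H(X\mid Y^p)=n\,\mathbb EI_W(f_p),$$
and the right side is nonincreasing in $p$ by concavity of $I_W$. Hence $\mathbb EI_W(f_1)\le n^{-c}/(1-p_0)$. By (3), $I_W(b)\ge M_1(W)(1-b^2)/2$. So $P_b(\mathcal C,W)=O(n^{-c})$, and the block bound follows as before. ∎

## References

1. S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister, E. Şaşoğlu, R. Urbanke. Reed–Muller codes achieve capacity on erasure channels. *IEEE Trans. Inf. Theory* 63 (2017).
2. G. Reeves, H. D. Pfister. Reed–Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity. *IEEE Trans. Inf. Theory* 70 (2024).
3. E. Abbe, C. Sandon. A proof that Reed–Muller codes achieve Shannon capacity on symmetric channels. FOCS 2023; arXiv:2304.02509.
4. H. D. Pfister, G. Reeves. From symmetry to capacity: nested codes on binary memoryless symmetric channels. arXiv:2504.15394.
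5. H. D. Pfister, N. Kashyap, J.-F. Chamberland, G. Reeves. Reed–Muller codes achieve the symmetric capacity on finite-state channels. arXiv:2604.15295.
6. J. Hązła, A. Samorodnitsky, O. Sberlo. On codes decoding a constant fraction of errors on the BSC. STOC 2021.
7. D. Kougang-Yombi, J. Hązła. Weight distribution bounds to relate minimum distance, list decoding, and symmetric channel performance. arXiv:2604.02994.
8. R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
9. H. J. Brascamp, E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22 (1976).
10. A. De, R. Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. STOC 2014; arXiv:1311.7178.
11. R. Herry, D. Malicet, G. Poly. Limit distributions for polynomials with independent and identically distributed entries. arXiv:2412.06749.
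12. A. El Alaoui, A. Montanari. An information-theoretic view of stochastic localization. *IEEE Trans. Inf. Theory* 68 (2022).
13. E. Şaşoğlu. *Polar Coding Theorems for Discrete Systems*. PhD thesis, EPFL, 2011.
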